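\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\cf}{{\rm cf}}
\newcommand{\otp}{{\rm otp}}
\newcommand{\dom}{{\rm dom}}
\newcommand{\rest}{{\restriction}}
\newcommand{\lex}{<_{\rm lex}}
\newcommand{\QED}{\hfill$\blacksquare$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}

\title{The relation $\omega_1^2\nrightarrow(\omega_1^2,3)^2$ holds in ZFC}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We answer a question of Erd\H os and Hajnal by constructing, in ZFC,
a triangle-free graph on $\omega_1^2$ with no independent set of order type
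$\omega_1^2$. We do the same for $\omega_2^2$, for $\omega_{\omega+1}^2$ and
for the squares of many other successor cardinals.
\end{abstract}

\noindent{\em 2020 Mathematics Subject Classification}\\
primary: 03E02,\quad secondary: 03E04, 03E05, 05C63

\setcounter{section}{-1}
\section{Introduction}
For an ordinal $\tau$, the relation $\tau\rightarrow(\tau,3)^2$ says that every
triangle-free graph on $\tau$ has an independent set of order type $\tau$. It
holds when $\tau$ is an infinite cardinal, by the Erd\H os--Dushnik--Miller
theorem. This paper is about ordinal squares of cardinals. Erd\H os and Hajnal
\cite{EH1} asked:
\[\mbox{does }\ \omega_1^2\rightarrow(\omega_1^2,3)^2\ \mbox{ hold?}\]
Counterexamples have been built from CH and from several other additional
hypotheses, but it has remained open whether the positive relation is
consistent (see \cite{Go} for a recent account). We show that it is refutable
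in ZFC.

The method has parallels in the work of Ros\l anowski and Shelah \cite{RS} on
ultraproducts of Boolean algebras. In \cite[3.5, 3.6]{RS} each generator of an
algebra receives a branch of a tree which has few nodes, and relations between
generators are decided at the level where their branches split. The shape of a
tree limits how these relations interact, while the small number of nodes makes
every large set meet one of them. A second theme of \cite{RS} is the
replacement of an infinite requirement by its finite versions. Our construction has
analogues of both. A vertex $(\alpha,\beta)$ carries a branch and an enumeration of the
interval $[\alpha,\beta)$. If the branches of two vertices split at level $m$,
we compare only the first $m$ terms of the two enumerations, and we draw an
edge if they interlace in one fixed way. Like the colouring in the proof of
\cite[2.7]{RS}, the branches also record order types.

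Section 1 describes the interlacing pattern and the graphs obtained from it. We
prove that these graphs are triangle-free and give a criterion for a set to
contain an edge.

Section 2 contains the answer to the question of Erd\H os and Hajnal
(Theorem~\ref{main}).

In section 3 we turn to $\lambda=\kappa^+$ for uncountable $\kappa$. We obtain
$\lambda^2\nrightarrow(\lambda^2,3)^2$ when $\kappa$ is regular and either
$\kappa^{<\kappa}=\kappa$ or $\kappa^{\aleph_0}>\kappa$, and when $\kappa$ is
singular and either strong limit or of countable cofinality. No assumption on
$2^\kappa$ is made. In particular the cases $\lambda=\aleph_2$ and
$\lambda=\aleph_{\omega+1}$ are settled in ZFC. For singular $\kappa$ the
branches come from the $\lambda$-systems of \cite[3.3]{RS}.
\bigskip

\noindent{\bf History:} Specker \cite{Sp} proved
$\omega^2\rightarrow(\omega^2,3)^2$ and $\omega^3\nrightarrow(\omega^3,3)^2$.
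Our pattern is a longer form of the one in his counterexample. Erd\H os and
Hajnal \cite{EH2} showed that a triangle-free graph on $\omega_1^2$ has
independent sets of all order types below $\omega_1^2$, so Theorem~\ref{main}
is sharp. Hajnal \cite{Ha} proved $\omega_1^2\nrightarrow(\omega_1^2,3)^2$ from
CH, and the corresponding relation for all successors of regular cardinals from
GCH. Baumgartner \cite{Ba1} treated successors of singular cardinals under GCH,
and also derived the negative relation from a Souslin tree. Takahashi \cite{Ta}
weakened CH to the stick principle, and Larson \cite{La} weakened it to
$\mathfrak d=\aleph_1$. Recently Golshani \cite{Go} obtained the negative
relation together with Martin's Axiom for $\sigma$-centered forcing notions. In
the other direction, Baumgartner \cite{Ba2} showed that ${\rm MA}_{\aleph_1}$
implies $\omega_1\cdot\omega\rightarrow(\omega_1\cdot\omega,3)^2$.

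Several of our tools are due to Todorcevic. Using the splitting level of two
reals to select a finite set of ordinals, and interlacing members of unbounded
families block by block, are familiar from his square-bracket colourings and
his oscillation theory (see \cite{To1}, \cite{To2}). Section 3 uses his
function $\rho_0$, and also the idea behind the Milner--Rado paradox \cite{MR}.
\bigskip

\noindent{\bf Notation:} The expressions $\lambda^2$, $\kappa^n$,
$\kappa^\omega$ and $\kappa^{\omega+1}$ denote ordinal powers, whereas
$\kappa^{\aleph_0}$, $\kappa^{<\kappa}$ and $2^\kappa$ denote cardinal powers.
We identify $5$ with $\{0,1,2,3,4\}$. An {\em interval} in $\lambda$ is a set
$[\gamma,\gamma']$ with $\gamma\leq\gamma'<\lambda$, and for intervals $I<I'$
means $\max I<\min I'$.

Sets of pairs of ordinals are ordered lexicographically. For
$X\subseteq\lambda\times\lambda$ we put
$X_\alpha=\{\beta:(\alpha,\beta)\in X\}$. If $\lambda$ is regular and
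$\otp(X)=\lambda^2$, then $|X_\alpha|=\lambda$ for unboundedly many
$\alpha<\lambda$. Indeed, if $\gamma<\lambda$ were above all such $\alpha$, we
would have $\otp(X)\leq\lambda\cdot\gamma+\lambda$.

\section{Graphs defined at splitting levels}
\subsection{The pattern.}

\begin{definition}
Let $a,b$ be functions from a set $J$ into the ordinals and let
$f:J\longrightarrow 5$. We write $a\lhd_f b$ if for all $i,j\in J$
\[b(j)<a(i)\quad\Longleftrightarrow\quad f(i)\geq f(j)+2.\]
\end{definition}

For example, suppose that we have intervals
\[(\otimes)\qquad I_0<I_1<I'_0<I_2<I'_1<I_3<I'_2<I_4<I'_3<I'_4\]
and that $a(i)\in I_{f(i)}$ and $b(i)\in I'_{f(i)}$ for all $i\in J$. Then
$a\lhd_f b$.

The relation $a\lhd_f b$ is preserved when $a,b,f$ are restricted to a subset
of $J$. Such a restriction may destroy the surjectivity of $f$, and for this
reason the next lemma allows one of its three functions not to be onto.

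\begin{lemma}
\label{pattern}
There are no functions $a,b,c,f,g,h$ on a set $J$ such that
\[a\lhd_f b,\qquad b\lhd_g c,\qquad a\lhd_h c,\]
$h$ is onto $5$, and at least one of $f,g$ is onto $5$.
\end{lemma}

\noindent PROOF: Suppose that there are. Taking $i=j$ in the definition, we see
that $a(i)\leq b(i)\leq c(i)$ for all $i\in J$. Hence $c(j)<a(i)$ implies both
$b(j)<a(i)$ and $c(j)<b(i)$. In other words,
\[(*)\qquad h(i)\geq h(j)+2\quad\Longrightarrow\quad f(i)\geq f(j)+2\ \mbox{
and }\ g(i)\geq g(j)+2.\]
Let $k\in\{f,g\}$ be onto $5$.

\begin{claim}
There are $i_0,\ldots,i_4\in J$ with $h(i_l)=k(i_l)=l$ for $l<5$.
\end{claim}
Proof of the claim: Whenever three indices have $h$-values $0,2,4$, their
$k$-values are $0,2,4$ too, by $(*)$. Since $h$ is onto, it follows that
$k(i)=h(i)$ whenever $h(i)$ is even. This provides $i_0,i_2,i_4$. Now choose
$i_1,i_3$ with $k(i_1)=1$ and $k(i_3)=3$. Then $h(i_1)$ and $h(i_3)$ are odd.
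If $h(i_1)=3$, then $(*)$ gives $k(i_1)\geq k(i_0)+2$, which is false. If
$h(i_3)=1$, then $(*)$ gives $k(i_4)\geq k(i_3)+2$, which is false too. The
claim follows.
\medskip

\noindent{\sc Case 1:}\ \ $k=f$.

\noindent For $l=0,1,2$ we have $c(i_l)<a(i_{l+2})\leq b(i_{l+1})$, the first
inequality by $a\lhd_h c$ and the second by $a\lhd_f b$. So
$g(i_{l+1})\geq g(i_l)+2$. Hence $g(i_3)\geq 6$, which is impossible.
\medskip

\noindent{\sc Case 2:}\ \ $k=g$.

\noindent For $l=0,1,2$ we have $b(i_{l+1})\leq c(i_l)<a(i_{l+2})$, the first
inequality by $b\lhd_g c$ and the second by $a\lhd_h c$. So
$f(i_{l+2})\geq f(i_{l+1})+2$. Hence $f(i_4)\geq 6$, which is impossible. \QED

\subsection{Frames and their graphs.}
In the rest of this section $\lambda$ is a regular uncountable cardinal.

\begin{definition}
\begin{enumerate}
\item A {\em $\lambda$-frame} on a set $W$ is a sequence
${\cal S}=\langle\theta,\bar J,\bar e,\bar t\rangle$ such that
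\begin{description}
\item[a)] $\theta$ is a limit ordinal and
$\bar J=\langle J_\xi:\xi<\theta\rangle$ is a $\subseteq$-increasing sequence
of sets, whose union we denote by $J$,
\item[b)] $\bar e=\langle e_u:u\in W\rangle$, where
$e_u:J\longrightarrow\lambda$,
\item[c)] $\bar t=\langle t_u:u\in W\rangle$ consists of pairwise distinct
functions from $\theta$ into the ordinals,
\item[d)] the set $T=\{t_u\rest\xi:u\in W,\ \xi<\theta\}$ has size less than
$\lambda$.
\end{description}
For distinct $u,v\in W$ we put
$\Delta(u,v)=\min\{\xi:t_u(\xi)\neq t_v(\xi)\}$.
\item The graph $G_{\cal S}$ has vertex set $W$. Suppose that $t_u\lex t_v$ and
$\xi=\Delta(u,v)$. Then $u$ and $v$ are adjacent if and only if
\[e_u\rest J_\xi\ \lhd_f\ e_v\rest J_\xi\quad\mbox{ for some function $f$ from
$J_\xi$ onto $5$.}\]
\end{enumerate}
\end{definition}

\begin{proposition}
\label{free}
For every $\lambda$-frame ${\cal S}$ the graph $G_{\cal S}$ is triangle-free.
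\end{proposition}

\noindent PROOF: Suppose that $u,v,w$ form a triangle, where
$t_u\lex t_v\lex t_w$. Let the surjections $f,g,h$ witness the edges $\{u,v\}$,
$\{v,w\}$, $\{u,w\}$, respectively. As $t_v$ lies between the other two
branches,
\[\xi\stackrel{\rm def}{=}\Delta(u,w)=\min\{\Delta(u,v),\Delta(v,w)\}.\]
Thus $h$ and at least one of $f,g$ have domain exactly $J_\xi$, and the domain
of the remaining function includes $J_\xi$. The restrictions of
$e_u,e_v,e_w,f,g,h$ to $J_\xi$ contradict Lemma~\ref{pattern}. \QED

To find an edge in a set it will be enough to find two vertices whose functions
have large gaps in the same places. These two vertices need not be adjacent
themselves.

\begin{definition}
Let $f$ be a function from a subset of $J$ into $5$ and let
$C\subseteq\lambda$. A vertex $u$ is {\em $(f,C)$-separated} if there are
intervals $I_0,\ldots,I_4$ in $\lambda$ and ordinals
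$\delta_0,\ldots,\delta_4\in C$ such that
\begin{description}
\item[a)] $e_u(i)\in I_{f(i)}$ for every $i\in\dom(f)$,
\item[b)] $\delta_l\leq\min I_l$ for $l<5$, and $\max I_l<\delta_{l+1}$ for
$l<4$.
\end{description}
\end{definition}

\begin{proposition}
\label{edge}
Let ${\cal S}$ be a $\lambda$-frame on $W$, let ${\cal F}$ be a family of fewer
than $\lambda$ functions from subsets of $J$ into $5$, and let $X\subseteq W$.
Then there is a club $C\subseteq\lambda$ with the following property.
\begin{quotation}
\noindent If $u,v\in X$ are distinct, $f\in{\cal F}$ has domain
$J_{\Delta(u,v)}$ and is onto $5$, and both $u$ and $v$ are $(f,C)$-separated,
then $X$ contains an edge of $G_{\cal S}$.
\end{quotation}
\end{proposition}

\noindent PROOF: Call a family ${\cal A}$ of $5$-tuples of intervals in
$\lambda$ {\em broad} if
\[(\forall\zeta_0)(\exists I_0\geq\zeta_0)(\forall\zeta_1)(\exists
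I_1\geq\zeta_1)\ldots(\forall\zeta_4)(\exists I_4\geq\zeta_4)\quad
\langle I_0,\ldots,I_4\rangle\in{\cal A}.\]
Here the $\zeta_l$ range over $\lambda$, and $I\geq\zeta$ means
$\min I\geq\zeta$.

If ${\cal A}$ is not broad, then there are functions
$Z_l(I_0,\ldots,I_{l-1})$ with values in $\lambda$ (for $l<5$, with $Z_0$ a
constant) such that no member of ${\cal A}$ satisfies
$I_l\geq Z_l(I_0,\ldots,I_{l-1})$ for all $l<5$. In this case let
$C({\cal A})$ be the set of all limit ordinals $\delta<\lambda$ such that
$Z_l(I_0,\ldots,I_{l-1})<\delta$ whenever $l<5$ and
$I_0,\ldots,I_{l-1}\subseteq\delta$. An interval is determined by its two
endpoints, so $C({\cal A})$ is a club.

For $\sigma\in T$ and $f\in{\cal F}$, let ${\cal A}_{\sigma,f}$ consist of the
tuples $\langle I_0,\ldots,I_4\rangle$ for which there is $x\in X$ such that
\[\sigma\subseteq t_x\quad\mbox{ and }\quad
(\forall i\in\dom(f))(e_x(i)\in I_{f(i)}).\]
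Let $C$ be the intersection of the clubs $C({\cal A}_{\sigma,f})$ over all
pairs $(\sigma,f)$ for which ${\cal A}_{\sigma,f}$ is not broad (and
$C=\lambda$ if there are no such pairs). There are fewer than $\lambda$ pairs,
so $C$ is a club.

\begin{claim}
If $u\in X$ is $(f,C)$-separated, $f\in{\cal F}$, and $\sigma\in T$ is an
initial segment of $t_u$, then ${\cal A}_{\sigma,f}$ is broad.
\end{claim}
Proof of the claim: Let $I_l,\delta_l$ (for $l<5$) witness that $u$ is
separated. Then $\langle I_0,\ldots,I_4\rangle\in{\cal A}_{\sigma,f}$. If this
family were not broad, each $\delta_l$ would lie in $C({\cal A}_{\sigma,f})$.
We would get $Z_l(I_0,\ldots,I_{l-1})<\delta_l\leq\min I_l$ for all $l<5$,
against the choice of the functions $Z_l$.
\medskip

Now let $u,v,f$ be as in the statement, say with $t_u\lex t_v$. Put
$\xi=\Delta(u,v)$, $\sigma=t_u\rest(\xi+1)$ and $\sigma'=t_v\rest(\xi+1)$. By
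the claim, both ${\cal A}_{\sigma,f}$ and ${\cal A}_{\sigma',f}$ are broad. So
we may choose ten intervals one after another, in the order in which they are
listed in $(\otimes)$ and each above the previous one, so that
\[\langle I_0,\ldots,I_4\rangle\in{\cal A}_{\sigma,f}\quad\mbox{ and }\quad
\langle I'_0,\ldots,I'_4\rangle\in{\cal A}_{\sigma',f}.\]
Let $x,y\in X$ witness these two memberships. Since $\sigma\subseteq t_x$ and
$\sigma'\subseteq t_y$, we have $t_x\lex t_y$ and $\Delta(x,y)=\xi$. By
$(\otimes)$ we have $e_x\rest J_\xi\lhd_f e_y\rest J_\xi$. Thus $x$ and $y$ are
adjacent. \QED

\section{The square of $\omega_1$}

\begin{theorem}
\label{main}
$\omega_1^2\nrightarrow(\omega_1^2,3)^2$.
\end{theorem}

\noindent PROOF: The set
$W=\{(\alpha,\beta):\alpha+\omega\leq\beta<\omega_1\}$ has order type
$\omega_1^2$. For each $u=(\alpha,\beta)\in W$ fix a bijection
$e_u:\omega\longrightarrow\{\gamma:\alpha\leq\gamma<\beta\}$. Fix also pairwise
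distinct functions $r_u:\omega\longrightarrow 2$ (for $u\in W$), and define
$t_u:\omega\longrightarrow\omega$ by
\[t_u(n)=2\cdot|\{i<n:e_u(i)<e_u(n)\}|+r_u(n).\]
The functions $t_u$ are pairwise distinct, because $t_u$ determines $r_u$.
Moreover, $t_u(n)$ determines the position of $e_u(n)$ among
$e_u(0),\ldots,e_u(n)$. Hence, by induction on $m$,
\begin{description}
\item[$(\oplus)$] if $t_u\rest m=t_v\rest m$ and $i,j<m$, then
$e_u(i)\leq e_u(j)\iff e_v(i)\leq e_v(j)$.
\end{description}
Together with $\theta=\omega$ and $J_m=m$, these functions form an
$\omega_1$-frame ${\cal S}$. By Proposition~\ref{free} the graph $G_{\cal S}$
is triangle-free.

Suppose that $X\subseteq W$ has order type $\omega_1^2$. We have to find an
edge in $X$. Let ${\cal F}$ be the countable family of all functions from a
natural number into $5$, and let $C$ be the club given by
Proposition~\ref{edge}. Put $\delta_0=\min C$, choose $\alpha\geq\delta_0$ such
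that $X_\alpha$ is uncountable, and then choose
\[\alpha<\delta_1<\delta_2<\delta_3<\delta_4\quad\mbox{ with
}\ \delta_1,\ldots,\delta_4\in C.\]
With each $u=(\alpha,\beta)\in X$ such that $\beta>\delta_4$ we associate the
numbers
\[n_0=e_u^{-1}(\alpha),\qquad n_l=e_u^{-1}(\delta_l)\quad(1\leq l\leq 4),\]
and the sequence $t_u\rest n$, where $n=\max\{n_0,\ldots,n_4\}+1$. There are
only countably many possibilities for these data, so they coincide for two
distinct vertices $u,v$. Let $m=\Delta(u,v)$. Then $m\geq n$. Define
$f:m\longrightarrow 5$ by
\[f(i)=|\{l\in\{1,2,3,4\}:e_u(n_l)\leq e_u(i)\}|.\]
We have $f(n_l)=l$ for $l<5$, so $f$ is onto. By $(\oplus)$, we get the same
function $f$ if we use $e_v$ in place of $e_u$.

For $l<5$ let $I_l$ be the least interval containing the finite set
$\{e_u(i):i<m,\ f(i)=l\}$. By the definition of $f$, we have
$\delta_l\leq\min I_l$, and $\max I_l<\delta_{l+1}$ when $l<4$. So $u$ is
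$(f,C)$-separated, and so is $v$ for the same reason. By
Proposition~\ref{edge}, the set $X$ contains an edge. \QED

\noindent{\bf Remark:}\ \ The proof uses a single uncountable column
$X_\alpha$, but it needs $\alpha\geq\min C$, and $C$ depends on $X$. This is
why it does not apply to sets of order type $\omega_1\cdot\gamma$ with $\gamma$
countable, in agreement with the positive results of \cite{EH2} and \cite{Ba2}.

\section{Larger successor cardinals}
\subsection{Monotone enumerations.}
Fix an infinite cardinal $\kappa$ and let $\lambda=\kappa^+$. For uncountable
$\kappa$ there may be too many order patterns to record along the branches.
Instead we enumerate all intervals monotonically, from one linear order.

Let $L={}^{<\omega}\kappa$ carry the Kleene--Brouwer order: $p<q$ if either $p$
properly extends $q$, or $p(n)<q(n)$ at the first place $n$ where both are
defined and differ. The empty sequence is the largest member of $L$. For limit
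$\beta<\lambda$ fix a cofinal set $C_\beta\subseteq\beta$ of order type at most
$\kappa$, and let $C_{\gamma+1}=\{\gamma\}$. Following \cite{To1}, define
$\rho_0(\gamma,\beta)\in L$ for $\gamma\leq\beta<\lambda$ by
$\rho_0(\beta,\beta)=\emptyset$ and
\[\rho_0(\gamma,\beta)=\langle\otp(C_\beta\cap\gamma)\rangle^\frown
\rho_0(\gamma,\min(C_\beta\setminus\gamma))\qquad\mbox{for }\gamma<\beta.\]
The next two properties are standard.

\begin{fact}
\label{walks}
\begin{enumerate}
\item If $\gamma<\gamma'\leq\beta$ then
$\rho_0(\gamma,\beta)<\rho_0(\gamma',\beta)$.
\item If $\delta\leq\beta$ and $\cf(\delta)=\kappa$, then
$\rho_0(\gamma,\beta)=\rho_0(\delta,\beta)^\frown\rho_0(\gamma,\delta)$ for all
sufficiently large $\gamma<\delta$.
\end{enumerate}
\end{fact}

\noindent PROOF: Both parts are proved by induction on $\beta$.

1) This is clear if $\gamma'=\beta$ or if
$C_\beta\cap\gamma\neq C_\beta\cap\gamma'$. Otherwise the two sequences have
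the same first term, and we apply the inductive hypothesis to
$\min(C_\beta\setminus\gamma)=\min(C_\beta\setminus\gamma')$.

2) This is clear if $\beta=\delta$. If $\beta>\delta$, then
$C_\beta\cap\delta$ has order type less than $\kappa$, so it is bounded in
$\delta$. Thus $C_\beta\cap\gamma=C_\beta\cap\delta$ for all sufficiently large
$\gamma<\delta$, and we apply the inductive hypothesis to
$\min(C_\beta\setminus\delta)$. \QED

Let $W=\{(\alpha,\beta):\alpha<\beta<\lambda\}$, a set of order type
$\lambda^2$. For $u=(\alpha,\beta)\in W$ and $p\in L$ put
\[e_u(p)=\min\{\gamma\in[\alpha,\beta]:p\leq\rho_0(\gamma,\beta)\}.\]
The function $e_u$ is non-decreasing. By \ref{walks}(1), for
$\gamma\in[\alpha,\beta]$ we have
\[(\odot)\qquad e_u(\rho_0(\gamma,\beta))=\gamma,\qquad\mbox{and}\qquad
\gamma<e_u(p)\iff\rho_0(\gamma,\beta)<p.\]

\subsection{Constructions from trees and scales.}

\begin{theorem}
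\label{general}
Let $\lambda=\kappa^+$ and assume one of the following.
\begin{description}
\item[(A)] $\kappa$ is regular, $\theta\in\{\omega,\kappa\}$, and there is a
set $R\subseteq{}^\theta\kappa$ of size $\lambda$ such that
$|\{r\rest\xi:r\in R,\ \xi<\theta\}|\leq\kappa$.
\item[(B)] $\theta=\cf(\kappa)<\kappa$, $\langle\mu_\xi:\xi<\theta\rangle$ is
an increasing sequence of regular cardinals above $\theta$ with supremum
$\kappa$, and $R\subseteq\prod_{\xi<\theta}\mu_\xi$ is the range of a
$\lambda$-sequence which is increasing and cofinal modulo bounded sets.
Moreover, $|\{r\rest\xi:r\in R\}|<\mu_\xi$ for every $\xi<\theta$.
\end{description}
Then $\lambda^2\nrightarrow(\lambda^2,3)^2$.
\end{theorem}

\noindent PROOF: Let $W$ and $e_u$ be as above, and let $t_u$ (for $u\in W$) be
pairwise distinct members of $R$. For $\xi<\theta$ put
\[J_\xi=\left\{\begin{array}{ll}
{}^{\leq\xi}\kappa&\mbox{in case (A), if }\theta=\omega,\\
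{}^{<\omega}\xi&\mbox{in case (A), if }\theta>\omega,\\
{}^{<\omega}(\sup_{\zeta<\xi}\mu_\zeta)&\mbox{in case (B).}
\end{array}\right.\]
These sets increase to $L$, so we have a $\lambda$-frame ${\cal S}$. By
Proposition~\ref{free}, it remains to find an edge of $G_{\cal S}$ in a given
set $X\subseteq W$ of order type $\lambda^2$.

Let ${\cal F}$ consist of the functions
\[J_\xi\ni p\ \longmapsto\ |\{l\in\{1,2,3,4\}:s_l<p\}|,\]
where $\xi<\theta$ and $s_1,\ldots,s_4\in L$. There are at most $\kappa$ of
them. Let $C$ be the club given by Proposition~\ref{edge}, and choose
$\alpha\geq\min C$ with $|X_\alpha|=\lambda$. Put $\eta_0=\alpha$, and for
$1\leq l\leq 4$ let $\eta_l$ be the supremum of the first $\kappa^{\omega+1}$
members of $C$ above $\eta_{l-1}$. Then $\cf(\eta_l)=\cf(\kappa)$ for
$l\geq 1$. Since $|L|=\kappa$, there are $p_0,\ldots,p_4\in L$ such that the
set
\[Y=\{(\alpha,\beta)\in X:\beta>\eta_4\ \mbox{ and }\
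\rho_0(\eta_l,\beta)=p_l\mbox{ for all }l<5\}\]
has size $\lambda$. Fix $\xi_0<\theta$ with $p_0,\ldots,p_4\in J_{\xi_0}$.

By a {\em choice of gaps} for a set $F\subseteq\lambda$ we mean a choice of
ordinals $\gamma_l,\gamma'_l\in C$ (for $1\leq l\leq 4$) such that
\[\eta_{l-1}<\gamma_l<\gamma'_l<\eta_l\quad\mbox{ and }\quad
F\cap(\gamma_l,\gamma'_l]=\emptyset.\]

\begin{claim}
\label{gaps}
\begin{enumerate}
\item If $\otp(F)<\kappa^\omega$, then there is a choice of gaps for $F$, and
each $\gamma_l$ may be taken arbitrarily large below $\eta_l$.
\item Suppose that $u=(\alpha,\beta)\in Y$, $\xi_0\leq\xi<\theta$, and we have
a choice of gaps for a set including $e_u[J_\xi]$. For $p\in J_\xi$ let
\[f_u(p)=|\{l\in\{1,2,3,4\}:\rho_0(\gamma_l,\beta)<p\}|.\]
Then $f_u\in{\cal F}$ is onto $5$ and $u$ is $(f_u,C)$-separated.
\end{enumerate}
\end{claim}
Proof of the claim: 1) Every nonempty final segment of
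$C\cap(\eta_{l-1},\eta_l)$ has order type $\kappa^{\omega+1}$. So $F$ cannot
meet $(\gamma,\gamma']$ for all pairs $\gamma<\gamma'$ of consecutive members
of such a segment.

2) By $(\odot)$, $f_u(p)$ is the number of $l$ with $\gamma_l<e_u(p)$, and
$e_u(p_l)=\eta_l$. Hence $f_u(p_l)=l$ for $l<5$. The intervals
\[[\alpha,\gamma_1],\quad[\gamma'_1,\gamma_2],\quad[\gamma'_2,\gamma_3],\quad
[\gamma'_3,\gamma_4],\quad[\gamma'_4,\beta]\]
and the members $\min C,\gamma'_1,\ldots,\gamma'_4$ of $C$ witness that $u$ is
separated.
\medskip

In view of Proposition~\ref{edge}, it is now enough to find distinct
$u,v\in Y$ with $\xi=\Delta(u,v)\geq\xi_0$, and a choice of gaps for a set
including $e_u[J_\xi]\cup e_v[J_\xi]$, such that $f_u=f_v$.
\medskip

\noindent{\sc Case (A).}\ \ There are distinct $u=(\alpha,\beta)$ and
$v=(\alpha,\beta')$ in $Y$ with $t_u\rest\xi_0=t_v\rest\xi_0$. Let
$\xi=\Delta(u,v)$ and $F=e_u[J_\xi]\cup e_v[J_\xi]$.

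We check that $\otp(F)<\kappa^\omega$. If $\theta>\omega$, then $|F|<\kappa$.
If $\theta=\omega$, then induction on $n$ shows that $J_n$ is well ordered, of
type at most $\kappa^n+1$. As $e_u$ and $e_v$ are non-decreasing, $F$ is then a
union of two sets of order type less than $\kappa^\omega$. This suffices,
because the ordinal $\kappa^\omega$ is a power of $\omega$.

For $1\leq l\leq 4$ we have $\cf(\eta_l)=\kappa$. So by \ref{walks}(2), for all
sufficiently large $\gamma<\eta_l$,
\[\rho_0(\gamma,\beta)={p_l}^\frown\rho_0(\gamma,\eta_l)=
\rho_0(\gamma,\beta').\]
By \ref{gaps}(1) there is a choice of gaps for $F$ in which every $\gamma_l$ is
that large. Then $f_u=f_v$.
\medskip

\noindent{\sc Case (B).}\ \ The functions $t_u$ for $u\in Y$ are cofinal in
$\prod_{\xi<\theta}\mu_\xi$ modulo bounded sets. So for some $\xi\geq\xi_0$ the
set $\{t_u(\xi):u\in Y\}$ is unbounded in $\mu_\xi$. There are fewer than
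$\mu_\xi$ restrictions $t_u\rest\xi$. Hence we find $Z\subseteq Y$ of size
$\mu_\xi$ such that $\Delta(u,v)=\xi$ for all distinct $u,v\in Z$.

Since $|J_\xi|<\mu_\xi$, the set $F=\bigcup_{u\in Z}e_u[J_\xi]$ has size less
than $\kappa$. Fix a choice of gaps for $F$. Each function $f_u$, for $u\in Z$,
is determined by four sets of the form $\{p\in J_\xi:s<p\}$ with $s\in L$. If
$s\notin J_\xi$ and $s'$ is the longest initial segment of $s$ lying in
$J_\xi$, then
\[\{p\in J_\xi:s<p\}=\{p\in J_\xi:s'\leq p\}.\]
So there are fewer than $\mu_\xi$ sets of this form. Consequently $f_u=f_v$ for
some distinct $u,v\in Z$. \QED

\begin{corollary}
\label{cor}
We have $(\kappa^+)^2\nrightarrow((\kappa^+)^2,3)^2$ in each of the following
cases:
\begin{enumerate}
\item $\kappa$ is regular, and either $\kappa^{<\kappa}=\kappa$ or
$\kappa^{\aleph_0}>\kappa$;
\item $\kappa$ is singular, and either $\cf(\kappa)=\omega$ or $\kappa$ is a
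strong limit cardinal.
\end{enumerate}
In particular, ZFC proves $\omega_2^2\nrightarrow(\omega_2^2,3)^2$ and
$\omega_{\omega+1}^2\nrightarrow(\omega_{\omega+1}^2,3)^2$.
\end{corollary}

\noindent PROOF: 1) Apply \ref{general}(A), with $\theta=\kappa$ if
$\kappa^{<\kappa}=\kappa$ and with $\theta=\omega$ if
$\kappa^{\aleph_0}>\kappa$. Any subset of ${}^\theta\kappa$ of size $\kappa^+$
may serve as $R$. Note that $\kappa=\aleph_1$ satisfies the first alternative
if CH holds and the second if CH fails.

2) Let $\theta=\cf(\kappa)$. By a theorem of Shelah \cite[Ch.~II, 1.5]{Sh},
there is an increasing sequence $\langle\mu_\xi:\xi<\theta\rangle$ of regular
cardinals with supremum $\kappa$ whose product contains a $\kappa^+$-sequence
that is increasing and cofinal modulo bounded sets. This property passes to
cofinal subsequences of the cardinals, so we may assume that $\mu_0>\theta$. We
may also assume that $|\prod_{\zeta<\xi}\mu_\zeta|<\mu_\xi$ for all
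$\xi<\theta$. This is automatic if $\theta=\omega$, and it is achieved by
thinning out if $\kappa$ is a strong limit cardinal. Now apply
\ref{general}(B). \QED

The first successor cardinal which Corollary~\ref{cor} does not settle in ZFC
is $\aleph_3$, where the case $2^{\aleph_0}\leq\aleph_2<2^{\aleph_1}$ is left.
Our constructions also say nothing about inaccessible cardinals. If $V=L$, the
second question below has a positive answer, by \cite{Ba1}.

\begin{problem}
\begin{enumerate}
\item Does ZFC prove $\omega_3^2\nrightarrow(\omega_3^2,3)^2$?
\item Suppose that $\lambda$ is regular and uncountable and that
$\lambda^2\rightarrow(\lambda^2,3)^2$. Must $\lambda$ be weakly compact?
\end{enumerate}
\end{problem}

\end{document}
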